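\documentclass[preprint,amsmath,amssymb,aps,pre]{revtex4-1}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\done}{\hfill$\square$}

\begin{document}

\title{How slowly do Poincar\'e recurrences decay\\
in higher-dimensional systems?}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Poincar\'e recurrences in Hamiltonian systems are observed to decay like
$P(t)\sim t^{-\gamma}$. Beyond two degrees of freedom, the exponent and
its origin have been inferred from simulations. We determine the exponent
rigorously for open sets of smooth symplectic maps in every sufficiently
high dimension. For each $\kappa>0$, an open and dense subset of these
maps satisfies $t^{-1-\kappa}\le P(t)\le t^{-1}$ at all large times, so
that generically $\gamma=1$. The trapping is (i) organized by resonant
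tori which exist for all perturbations, and (ii) takes place in resonance
channels with a chaotic cross section. Orbits (iii) diffuse along these
channels and (iv) are released at their ends. For a generic map the same
exponent occurs (v) for suitable initial regions near every Diophantine
regular torus. The dimension required is very large, and four-dimensional
maps are not covered.
\end{abstract}

\maketitle

Regular and chaotic motion coexist in Hamiltonian systems ranging from
planetary orbits to accelerator beams and vibrating molecules. A chaotic
orbit can be held up near the regular motion for a very long time, and
these rare episodes control correlations and transport. They are measured
by the Poincar\'e recurrence statistics $P(t)$, the fraction of an initial
region which has not yet come back at time $t$. Simulations give a power
law $P(t)\sim t^{-\gamma}$~\cite{ChiShe,Kar}.

For two degrees of freedom there is an accepted explanation. Markov models
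for the hierarchy of islands and partial barriers reproduce the power
law~\cite{MeiOtt} and suggest a universal exponent close to
$1.57$~\cite{CriKet}.

In higher dimensions neither the exponent nor the mechanism is settled.
Simulations have given exponents near $1.3$~\cite{She} as well as
exponents which grow with the dimension~\cite{AltKan}. Lange, B\"acker,
and Ketzmerick~\cite{LanBaeKet} found $\gamma\approx1.6$ in a
four-dimensional map and traced it to resonance channels. They left open
which of two processes is responsible: transport across partial barriers,
or a conjectured stochastic motion with drift along the channels. Both
have since been studied numerically~\cite{FirBaeKet,SchBaeKet}. Rigorous
power laws are known for special maps, e.g., with a neutral fixed
point~\cite{EslLiv}. Theorems on generic Arnold
diffusion~\cite{KalZha,Gul} provide orbits, but not the volume estimates
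needed for $P(t)$. Diffusion driven by a chaotic subsystem has been
derived in the limit of a small parameter~\cite{Dol,DolLiv,BluDeSZha},
which does not give the long-time tail of a fixed map. To our knowledge,
the exponent has not been determined for any open set of smooth symplectic
maps with a mixed phase space.

In this paper we prove that $\gamma=1$ generically in such open sets, and
that diffusion along resonance channels suffices to produce this exponent.
We (i) find resonant tori of arbitrarily high order $N$ in every map of an
open set. At distance $s$ from such a torus there is (ii) a chaotic
channel whose volume is a power of $s$ \emph{independent of $N$}. The
(iii) diffusion along it takes a time of roughly $s^{-2N}$, after which
the orbits are (iv) released. Large $N$ therefore gives a decay almost as
slow as volume preservation permits. Finally, (v) the construction applies
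near any Diophantine regular torus. The physical picture in (iii) is that
of diffusion driven by a chaotic layer~\cite{Chi} and of scattering on
resonances~\cite{ArnKozNei}. Our estimates adapt the method of standard
pairs~\cite{Dol,BluDeSZha}. The use of additional actions as parameters
follows Refs.~\cite{Fay,FayParSapSea}.

{\it System and main result.}--- Let $f$ be a smooth symplectic map of a
closed $2n$-dimensional manifold, and let $U$ be an open initial region
with smooth nonempty boundary. We define $P(t)$ as the volume fraction of
$U$ whose first return time exceeds $t$. The points outside $U$ which
first enter $U$ at time $t\ge1$ satisfy~\cite{Kac}
\begin{equation}
\label{eq:kac}
\vol\{\text{first entry at time }t\}=\vol(U)\,P(t).
\end{equation}
Thus $P$ is summable. It is also nonincreasing, so $tP(t)\to0$. Spaces of
maps carry the $C^\infty$ topology, and a property is generic if it holds
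on a countable intersection of open dense sets.

{\bf Theorem.} {\it There is $n_0$ such that for every $n\ge n_0$, every
such manifold, and every $U$ there is a nonempty open set $\mathcal U$ of
symplectic maps with the following property. For each $\kappa>0$, all maps
in an open and dense subset of $\mathcal U$ satisfy
\[
t^{-1-\kappa}\le P(t)\le t^{-1}\qquad\text{for all sufficiently large }t.
\]
In particular, for generic $f\in\mathcal U$ the limit
$\gamma=-\lim_{t\to\infty}\log P(t)/\log t$ exists and equals $1$.}

{\bf Corollary.} {\it For a generic symplectic map with $n\ge n_0$, every
open set which meets a smooth invariant Lagrangian torus with Diophantine
rotation contains a ball $U$ for which $\gamma=1$.}

The set $\mathcal U$ is a neighborhood of the following map. Put $n=m+4$
and use angles $\theta\in\mathbb T^m$, actions $I=(I_0,\dots,I_{m-1})$,
and normal variables $\zeta=(z,w,u)$. Here $z\in\R^4$,
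$w=\sqrt{2J}e^{i\varphi}\in\mathbb C$, and $u=(x,y)\in\R^2$. Let $k$ be
the universal integer fixed in (ii). Let $\Pi_1,\dots,\Pi_{m-1}$ be a
basis of the polynomials in $\zeta$ of degree less than $k$ which vanish
at $0$ and do not depend on $\varphi$, followed by zeros if $m$ is larger
than necessary. This determines $n_0$. Define
\begin{equation}
\label{eq:H0}
H_0=\omega_*\cdot I+I_0^{m+1}
+\sum_{i=1}^{m-1}I_i\bigl(I_0^i+\Pi_i(\zeta)\bigr)+\beta_*J+G(u),
\qquad G=\frac{y^{20}-x^{20}}{20},
\end{equation}
with $(\omega_*,\beta_*,2\pi)$ Diophantine, near the domain
$\mathcal D=\{|I|,|\zeta|\le2\ell\}$. For small $\ell$ this domain fits,
with a product of annuli for $(\theta,I)$, into a Darboux ball in which
$U=\{x+y>\ell/2\}$. We extend $H_0$ to the manifold and call its time-one
map $f_0$. The extension may contain a nondegenerate elliptic island, and
then all nearby maps have a positive volume of regular tori.

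A symplectic map close to the identity has a generating function on a
ball. Hence, for orbits in $\mathcal D$, small perturbations of the map
are the same as small perturbations of the Hamiltonian with period one in
$t$. We ignore terms depending on $t$ alone.

{\it (i) Persistence of resonant tori.}--- Fix $q=k+m+2$ and a small
constant $c_0$, depending only on $H_0$ and $\ell$. Let $\beta/2\pi$ be a
reduced fraction with denominator $N>k$. A \emph{chart of order $N$} for a
Hamiltonian is a time-periodic symplectic change of coordinates near
$\mathcal D$ which moves points by less than $c_0$ and yields a
Hamiltonian $Z+R$ with three properties:

(a) $Z+R$ differs from $H_0$ by less than $c_0$ in $C^q(\mathcal D)$.

(b) $Z$ is the average of $Z+R$ over $\theta$ and over the shifts
$(\varphi,t)\mapsto(\varphi+\beta t',t+t')$. The remainder $R$ is flat,
i.e., vanishes to all orders, on the torus $I=\zeta=0$.

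(c) At $I=0$ one has $Z=\beta J+G+O(|\zeta|^k)$, and the frequency
$\omega=\partial_IZ$ of the torus makes $(\omega,2\pi)$ Diophantine.

In the frame rotating with frequency $\beta$, the term $\beta J$
disappears and $Z$ is autonomous with an $N$-fold symmetry,
\begin{equation}
\label{eq:nf}
Z=Z_0(I,z,u,J)+\Real\bigl(C(I,z,u,J)\,w^N\bigr)+O(|w|^{2N}),
\qquad c_N=C(0).
\end{equation}

{\bf Lemma 1.} {\it (1) All Hamiltonians in a fixed neighborhood of $H_0$
have a chart for every such $\beta$ in a fixed interval around $\beta_*$.
(2) Having a chart of order $N$ with $c_N\ne0$ is an open condition.}

We use Moser's theorem on modifying terms~\cite{Mos} in its smooth,
parametrized, and structure-preserving version~\cite{Wag}, with $t$ as an
additional angle. In our setting it reads as follows. Give $I$ weight $2$
and $\zeta$ weight $1$. Let
$Z_p=\omega\cdot I+\beta J+(\text{weight}\ge3)$ be a smooth family of
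time-periodic Hamiltonians, with $p$ in a compact box and $2\beta$ away
from $2\pi\mathbb Z$. Fix Diophantine constants $\alpha_0,\varrho$ and a
finite order of differentiability. For every sufficiently small smooth
perturbation $H_1$ there are symplectic changes of coordinates $\Psi_p$
and modifying terms $\Delta_p$. The latter are linear combinations of the
$I_i$, of $J$, and of the monomials of degree $1$ and $2$ in $(z,u)$. Both
$\Psi_p-\mathrm{id}$ and $\Delta_p$ are of the size of a finite-order norm
of $H_1$, together with their derivatives up to the fixed order, including
those in $p$. Whenever
\begin{equation}
\label{eq:dio}
|l\cdot\omega+j\beta+2\pi l'|\ge\alpha_0|l|^{-\varrho}
\qquad(l\in\mathbb Z^m\setminus\{0\},\ l'\in\mathbb Z)
\end{equation}
holds for $|j|\le2$, the map $\Psi_p$ is smooth and transforms
$Z_p+H_1+\Delta_p$ into $\omega\cdot I+\beta J+(\text{weight}\ge3)$. We
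eliminate the modifying terms by Herman's method~\cite{BroHuiSev}.

{\it Proof of Lemma 1.} In case (1) put $Z=H_0$ and $R=0$. In case (2)
work in the given chart and keep $\beta$ fixed. Cut off $R$ at distance
$r$ from the torus, add the perturbation, and call the sum $H_1$. Since
$R$ is flat, $H_1=O(r^2)$ in any prescribed norm if $r$ is small and the
perturbation is smaller still. In case (1) we require
$|\beta-\beta_*|\le r^2$.

Replace $I$ by $\bar I+I$. Apply the theorem to the family $Z_p$,
$p=(\omega,\beta,\bar I)$, whose part of weight at least $3$ is that of
$Z(\bar I+I,\zeta,t)$. Then perform Birkhoff steps up to weight $q'=2q+8$
in case (1) and $q'=2q+8+N$ in case (2), retaining exactly resonant terms.
The small divisors are those in Eq.~\eqref{eq:dio} with $|j|\le q'$. We
cut off their reciprocals smoothly where Eq.~\eqref{eq:dio} fails. As $Z$
is already in normal form, the resulting coefficients differ from those of
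$Z$ by $O(r^2)$, with $m+1$ derivatives in $p$.

Now impose three sets of equations on $(\omega,\bar I)$. First,
$Z_p+\Delta_p=Z(\bar I+I,\zeta,t)$ up to a constant. Second, the normal
form at $I=0$ equals $G$ in degrees $3,\dots,k-1$. Third, $\bar I_i=0$ for
those $i\ge1$ with $\Pi_i=0$. For the unperturbed $H_0$ and
$\beta=\beta_*$, these equations are regular and define the curve
\[
\bar I_1=\dots=\bar I_{m-1}=0,\qquad
\omega=\omega_*+\bigl((m+1)\bar I_0^m,\bar I_0,\dots,\bar I_0^{m-1}\bigr).
\]
For small $c_0$ and $r$, the implicit function theorem gives a solution
curve on which the first $m$ derivatives of $\omega(\bar I_0)$ are
uniformly independent. On its arc $|\bar I_0|\le r^2$, we have
$\bar I=O(r^2)$ and the frequencies are within $O(r^2)$ of the original
ones.

Let the original frequencies satisfy Eq.~\eqref{eq:dio} for $|j|\le q'$
with constants $2\alpha_0,\varrho_0$. Then Eq.~\eqref{eq:dio} holds on the
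whole arc for $|l|\le r^{-1/(\varrho_0+1)}$. By Pyartli's
estimate~\cite{Pya}, each remaining triple $(l,j,l')$ excludes a set of
$\bar I_0$ of measure $O(|l|^{-\varrho/m})$, and only $O(|l|)$ values of
$l'$ matter. If $\varrho$ was chosen large, the total is $o(r^2)$. Thus
some point of the arc satisfies all conditions.

There the frequencies are Diophantine and $\beta/2\pi$ is rational, so the
Birkhoff steps can be continued to all orders. The remaining generating
functions vanish to order greater than $q+4$. Cutting them off close to
the torus, as in Borel's lemma, makes their total effect arbitrarily small
in $C^q$. The discarded part of $R$ vanishes near the new torus, which has
moved by $O(r^2)$. This gives a chart. In case (2), $c_N$ has changed by
$O(r^2)$. \done

Sections (ii)--(iv) prove the following estimate.

{\bf Proposition.} {\it There is $K$, depending only on $n$, such that a
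chart of order $N$ with $c_N\ne0$ implies $P(t)\ge c\,t^{-1-K/N}$ for some
$c>0$ and all large $t$.}

{\it Proof of the Theorem.} Take $\mathcal U$ from Lemma 1(1) and a large
prime $N>K/\kappa$. Every map in $\mathcal U$ has a chart of order $N$.
Adding a small multiple of $\Real(w^Ne^{-iN\beta t})$ in this chart
preserves (a)--(c) and shifts $c_N$. Hence $c_N\ne0$ on a dense set, which
is open by Lemma 1(2). The Proposition gives the lower bound and
Eq.~\eqref{eq:kac} the upper bound. \done

{\it (ii) Chaotic resonance channels.}--- A channel has three parts. A
chaotic flow in $z$ drives the phase $\varphi$, the action $J$ is the
coordinate along the channel, and a gate in $u$ opens at both ends.

For the chaotic flow we use an observation of Beiner~\cite{Bei}. A closed
non-orientable hyperbolic surface of Euler characteristic $-4$ has a
Lagrangian embedding in $\R^4$~\cite{Giv}. After a dilation, its Weinstein
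neighborhood contains a shell $\Sigma\times[-1,1]$, where $\Sigma$ is the
unit cotangent bundle. The second coordinate $E$ generates the geodesic
flow $\phi^\tau$. In the frame $(e_u,e_0,e_s,\partial_E)$ of unstable,
flow, stable, and energy directions, the linearized flow is
$\operatorname{diag}(e^\tau,1,e^{-\tau},1)$. Where the sign of $e_u$
matters we pass to a double cover.

Around a nonperiodic orbit take a flow box $|y_0|\le3$,
$|y_1|,|y_2|\le r_0$, with $\partial_{y_0}=e_0$ and
$\partial_{y_1}=e^{y_0}e_u$. Let $\mathcal B$ be the ball of radius
$2r_1\ll r_0$ in these coordinates. We need a smooth function $a_*$ on
$\Sigma$ which equals $y_0^2+y_1^2+y_2^2-r_1^2$ on $\mathcal B$, is
positive elsewhere, and satisfies
\begin{equation}
\label{eq:sigma}
\sigma_0<|\sigma|<2\sigma_0\ \text{ on }\overline{\mathcal B},\qquad
\sigma=\int_0^\infty e^{-\tau}(e_ua_*)\circ\phi^{-\tau}\,d\tau ,
\end{equation}
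for some $\sigma_0>0$. Start from any function with the first two
properties and add a large multiple of $r_0a_1(y_0)a_2(y_1/r_0,y_2/r_0)$.
Here $a_1,a_2\ge0$ are bump functions, $a_1$ has integral one and support
in $(-2,-1)$, and $\partial_1a_2=1$ near $0$. On $\mathcal B$ this product
contributes $e^{-y_0}$ to $\sigma$. Earlier passages through the box add
an error which tends to zero with $r_0$, since their time lag diverges
while the derivative of the product along $e_u$ stays bounded. This gives
Eq.~\eqref{eq:sigma}.

The gate is built from the functions
\[
Q=\frac{\hat y^2}{2}+\mu\hat x-\frac{\hat x^3}{3},\qquad \mu=1-X^2,\qquad
S=\eta+\Omega\,(9Q^2-4\mu^3)^2
\]
of $\hat u=(\hat x,\hat y)$ and $X$. The flow of $Q$ has an island for
$|X|<1$ and none for $|X|>1$. With $\eta$ small and $\Omega$ large, the
speed $S$ is large on a ring inside the island but small on the
separatrix. As $9Q^2-4\mu^3$ is a polynomial combination of $\hat y$ and
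$\hat x^2-\mu$, on bounded sets
\begin{equation}
\label{eq:S}
\eta\le S\le\eta+C\Omega|\nabla Q|^2 .
\end{equation}
The constant $\eta$ is fixed by Lemmas 2 and 4 in terms of the shell,
$a_*$, and $Q$ only. Choose polynomials $h,a$ on $\R^4$ which are
$\eta$-close to $E,a_*$ in $C^2$ on the shell. Let $B$ be $200$ plus the
larger of their degrees, and set $k=20B+2$.

For small $s>0$ we introduce the scales
\[
\Omega=s^{-1},\quad\Lambda=s^{-10},\quad\delta=\Lambda^{-10},\quad
b=s^B,\quad\nu=b^{15},\quad\eps=\frac{N|c_N|(\sqrt2s)^N}{\nu b},
\]
and the variables $z=s\hat z$, $J=s^2+bX$, $u=b\hat u$, $\tau=\nu t$. Only
$\eps$ depends on $N$. Note that $s^{k-2}=b^{20}$ and
$\eps\le\Lambda^{-80}$. Unless stated otherwise, constants in $O(\cdot)$
and $\lesssim$ may depend on the chart and on the order of a derivative,
but not on $s$ or on time. Those in $O(\eta)$ are universal. The function
\[
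W=\nu\Bigl(s^2h(\hat z)+\Lambda bXa(\hat z)+b^2\int_0^QS\,dQ\Bigr)
\]
is a polynomial in $\zeta$ of degree less than $k$. Its coefficients are
$O(b)$, because the integral has degree $15$ in $(\hat u,X)$. By
Eq.~\eqref{eq:H0} and property (a), the Taylor coefficients of $Z_0$ of
degrees $1,\dots,k-1$ depend submersively on $I$. Hence there is
$I_s=O(b)$ with
\begin{equation}
\label{eq:Z0}
Z_0=e(I)+W+G+\bigl(\text{polynomial with coefficients }O(|I-I_s|)\bigr)
+O(|\zeta|^k).
\end{equation}

Collect the remaining variables in
$v=(b^{-20}(I-I_s),\nu\delta\theta,\nu\delta t)$. Let a prime denote
$d/d\tau$, let $V$ be the Hamiltonian vector field of $h$, and put
$\mathbf n=(\partial_{\hat y}Q,-\partial_{\hat x}Q)$. For $\hat z$ in the
shell and bounded $X$, $\hat u$, $b^{-20}(I-I_s)$,
Eqs.~\eqref{eq:nf} and \eqref{eq:Z0} give the exact equations of motion
\begin{equation}
\label{eq:ode}
\begin{aligned}
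\hat z'&=V(\hat z)+\delta(F+\mathcal R),&
\hat u'&=S\mathbf n+\delta F+\mathcal R,\\
\varphi'&=\Lambda a(\hat z)+\delta(F+\mathcal R),\qquad&
v'&=\delta F+\mathcal R,\\
X'&=\eps\Real(ge^{iN\varphi})+\delta\eps^2\tilde F,\qquad&
\mathcal R&=\eps\Real(Fe^{iN\varphi})+\delta\eps^2\tilde F .
\end{aligned}
\end{equation}
Each $F$ and $\tilde F$ stands for a function which is bounded with all
derivatives, uniformly in $s$, and $F$ does not depend on $\varphi$. The
terms $\delta F$ come from $Z_0$ and from the time variable. The terms
$\tilde F$ contain $R$ and $O(|w|^{2N})$. The amplitude is
$g=g_0(\hat z)+\delta F$ with $|g_0|=1+O(s)$.

To avoid stopping times we extend Eq.~\eqref{eq:ode} globally, leaving it
unchanged for $|E|\le3/4$ and in a large box in $X$, $\hat u$, and
$b^{-20}(I-I_s)$. Outside, we cut off $F$, $\tilde F$, and the deviations
of $V,a,g_0$ from $e_0,a_*$, and a constant. We also cut off $\mu\hat x$,
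and let $\mu$, $\nabla Q$, and the argument $Q$ of $S$ saturate, keeping
$|\nabla Q|\ge1$ for large $\hat u$. Then Eq.~\eqref{eq:S} holds
everywhere, $S$ still depends on $(Q,X)$ only, and all derivatives of
$S\mathbf n$ are $O(\Omega)$.

{\it (iii) Diffusion along a channel.}--- We start the extended system on
a complete unstable horocycle with arclength $\xi\in\R$, all other initial
coordinates being fixed. Expectations $\E$ refer to the density
$\rho=1/(\pi\cosh\xi)$. At time $\tau$ write
$\partial_\xi\hat z=\lambda(e_u+\alpha)$, with $\alpha$ in the span of the
other three frame vectors. Put $D=\lambda^{-1}\partial_\xi$ and
$\varkappa=\lambda'/\lambda$. For any function $A(\xi,\tau)$ one has
$(DA)'=D(A')-\varkappa DA$, and hence
\begin{equation}
\label{eq:comm}
(D^jA)'=D^j(A')-j\varkappa D^jA
-\sum_{i=1}^{j-1}c_{ij}\,D^{j-i}\varkappa\,D^iA
\end{equation}
with combinatorial constants $c_{ij}$. Let $\Xi=(X,\hat u,v)$,
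$d_j=1+\eps\Lambda^{j+1}$, and $\tau_*=\log^2\Lambda$.

{\bf Lemma 2.} {\it For small $\eta$ and $s$, at all times,
$\alpha=O(\eta)$, $\varkappa=1+O(\eta)$, and for $j\ge1$
\[
|D^j\Xi|\lesssim\Lambda^{-1/2}d_j,\qquad
|D^{j-1}\alpha|+|D^{j-1}\varkappa|+\Lambda^{-1}|D^j\varphi|
\lesssim1+\delta d_j .
\]
For $\tau\ge\tau_*$ one has $\sigma_0<|D\varphi|/\Lambda<2\sigma_0$ over
$\mathcal B$.}

{\it Proof.} We first show that the fast gate expands slowly in a suitable
norm. With $n_*=(|\mathbf n|^2+\Omega^{-2})^{1/2}$ define, for
$\mathbf e\in\R^2$,
\[
|\mathbf e|_Q=\Omega^3|dQ(\mathbf e)|+|\mathbf e|/n_*,\qquad
|\mathbf e|\lesssim|\mathbf e|_Q\lesssim\Omega^3|\mathbf e| .
\]
The linearized gate equation is
$\mathbf e'=S\mathsf M\mathbf e+(\partial_QS)\,dQ(\mathbf e)\,\mathbf n$,
where $\mathsf M=\partial_{\hat u}\mathbf n$ is traceless. Along an orbit
$\mathbf n'=S\mathsf M\mathbf n+O(\delta)$. Since $dQ(\mathbf e)$ is the
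area spanned by $\mathbf e$ and $\mathbf n$, its derivative is
$O(\delta|\mathbf e|)$. The logarithmic growth rates of $\mathbf e$ and
$\mathbf n$ under $\mathsf M$ differ by at most a constant times the sine
of their angle, $|dQ(\mathbf e)|/(|\mathbf e||\mathbf n|)$. With
Eq.~\eqref{eq:S} this gives
\[
(|\mathbf e|/n_*)'\le C(\eta+\Omega^{-1})\,|\mathbf e|/n_*
+C\Omega^2|dQ(\mathbf e)| .
\]
Thus $|\mathbf e|_Q$ grows at a rate $O(\eta)$. We use
$\|D^j\Xi\|=\Lambda^{1/2}|D^jX|+|D^j\hat u|_Q+|D^jv|$. In this norm the
dependence of the gate on $X$ adds a rate
$O(\Omega^4\Lambda^{-1/2})=O(s)$.

Let $j=1$. Initially $\alpha$, $D\varphi$, and $D\Xi$ vanish. As long as
$|\alpha|\le1$, $|D\varphi|\le\Lambda^2$, and $\|D\Xi\|\le1$, we have
$\varkappa=1+O(\eta)$ and
\begin{align*}
\alpha'&=\bigl(\operatorname{diag}(0,-1,0)-\varkappa\bigr)\alpha+O(\eta),\\
(D\varphi/\Lambda)'&=e_ua_*-\varkappa D\varphi/\Lambda+O(\eta+|\alpha|),\\
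\|D\Xi\|'&\le-\tfrac12\|D\Xi\|+O(\Omega^3\delta+\eps\Lambda^{5/2}).
\end{align*}
These relations improve the three assumed bounds, which therefore hold for
all times. Over bounded times $\hat z$ follows the geodesic flow up to
$O(\eta)$. So for $\tau\ge\tau_*$ and small $\eta$, the second equation
makes $D\varphi/\Lambda$ as close to $\sigma$ as we wish.

For $j\ge2$ we use induction, with $d_id_l\lesssim d_{i+l}$ and
$\delta d_{i+1}\le d_i$. Apply Eq.~\eqref{eq:comm} to $\varphi$ and $\Xi$,
and at order $j-1$ to $\alpha$. The highest derivatives satisfy linear
equations whose diagonal parts contract at a rate of at least $1/2$. The
sources formed from lower derivatives are bounded by the chain rule:
\begin{itemize}
\item functions of $(\hat z,\alpha)$ give $O(1+\delta d_j)$;
\item the terms $\delta F$ give $O(\delta d_j)$;
\item the terms $\mathcal R$ and $X'$ give $O(\eps\Lambda^j)$, since
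$|D^i\varphi|\lesssim\Lambda^i$ for $i<j$;
\item the gate gives $O(\Omega\Lambda^{-1}d_j)$, since each product has at
least two factors $D^i\Xi$.
\end{itemize}
The lower-order sums in Eq.~\eqref{eq:comm} obey the claimed bounds.
Altogether the source for $\Xi$ is $O(\Lambda^{-1/2}d_j)$ in the norm
$\|\cdot\|$. The only coupling of order one between highest derivatives is
from $D^{j-1}\alpha$ to $D^j\varphi/\Lambda$, and it is triangular. Let
$M_1$ and $M_2$ be the suprema of $|D^{j-1}\alpha|+|D^j\varphi|/\Lambda$
and of $\|D^j\Xi\|$ over a finite time interval. Then
\[
M_1\lesssim1+\delta d_j+\delta(M_1+M_2),\qquad
M_2\lesssim\Lambda^{-1/2}(d_j+M_1+M_2),
\]
and $|D^{j-1}\varkappa|\lesssim1+\delta d_j+M_1+\delta M_2$. For small $s$
this proves the claim. Only finitely many $j$, depending on $N$, are used
below. \done

{\it (iii.a) Random phases.}--- Let $\chi$ be a cutoff on $\Sigma$ which
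is supported in $\mathcal B$ and equals one near $\{a_*\le0\}$. Consider
either a general amplitude $F$ with $\vartheta=1$, or $F=g$ with
$\vartheta=\delta$. Put
\[
A_\tau=\chi\Real(Fe^{iN\varphi}),\qquad
Y_\tau=\eps\int_{\tau_*}^\tau A_{\tau'}\,d\tau',
\]
and $Y_\tau=0$ for $\tau\le\tau_*$.

{\bf Lemma 3.} {\it Along every orbit,
\begin{equation}
\label{eq:path}
\eps\int_0^\tau\Real(Fe^{iN\varphi})\,d\tau'
=Y_\tau+O(\eps\tau_*+\vartheta\eps^2\tau).
\end{equation}
For $0\le\tau_0\le\tau\le(\vartheta\eps\Lambda^2)^{-2}$,}
\begin{equation}
\label{eq:four}
\E|Y_\tau-Y_{\tau_0}|^4\lesssim\bigl(\eps^2\tau_*^2(\tau-\tau_0)\bigr)^2 .
\end{equation}

{\it Proof.} By induction in Eq.~\eqref{eq:ode}, the $j$th time derivative
of $\Xi$, and thus of any $F$, is $O(\Omega^j+\eps\Lambda^j)$. For
$\hat z$, $g$, and $\varphi'/\Lambda$ it is
$O(\Omega^j+\delta\eps\Lambda^j)$. On the support of $1-\chi$ we have
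$\varphi'\gtrsim\Lambda$. Split time by a smooth partition of unity into
pieces of bounded length and integrate by parts $j$ times. Each interior
piece of $\int(1-\chi)Fe^{iN\varphi}$ is
$O((\Omega/\Lambda)^j+\vartheta\eps)$, which is $O(\vartheta\eps)$ for
large $j$. The end pieces are $O(1)$. This proves Eq.~\eqref{eq:path}.

On the support of $\chi$ we integrate by parts along the curve, using
$\E[DA]=-\E[\psi A]$ with $\psi=D\log(\rho/\lambda)$. From
$\psi'=-D\varkappa-\varkappa\psi$, Eq.~\eqref{eq:comm}, and Lemma 2 we get
$|D^{i-1}\psi|\lesssim1+\delta d_{i+1}$.

A quantity frozen at an earlier time $\tau'$ satisfies
Eq.~\eqref{eq:comm} with $A'=0$. Its $j$th derivative $D^j$ at time $\tau$
is therefore at most $e^{-(\tau-\tau')/2}$ times a power of $\Lambda$. We
may assume $\tau_0\ge\tau_*$. Let $\tilde Y$ be the value of
$Y-Y_{\tau_0}$ at time $\max(\tau_0,\tau-\tau_*)$. Then
$|D^j\tilde Y|\lesssim\eps$ at time $\tau$ for all $j\ge1$.

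After $j$ integrations by parts, $\E[\tilde Y^r\chi Fe^{iN\varphi}]$ gains
a factor $\Lambda^{-j}$. The integrand is a sum of products of factors
$D^i(\tilde Y^r)$, $D^i(\chi F)$, $D^i(\Lambda/D\varphi)$, and
$D^{i-1}\psi$, whose indices $i$ add up to $j$. Factors of the last three
kinds are $O(1+\vartheta\eps\Lambda^{i+2})$, so their product is
$O(1+\vartheta\eps\Lambda^{j+2})$. For large $j$ we obtain
\begin{equation}
\label{eq:rpa}
|\E[\tilde Y^rA_\tau]|\lesssim\vartheta\eps\Lambda^2\,
\E(|\tilde Y|+\eps)^r,\qquad r=1,3 .
\end{equation}
Let $M$ be the supremum of the $L^4$ norm of $|Y-Y_{\tau_0}|+\eps\tau_*$
on $[\tau_0,\tau]$. Differentiate the fourth moment, use
$Y_\tau-Y_{\tau_0}=\tilde Y+O(\eps\tau_*)$ and Eq.~\eqref{eq:rpa}, and
integrate. This gives
\[
M^4\lesssim(\eps\tau_*)^4
+(\tau-\tau_0)\bigl(\vartheta\eps^2\Lambda^2M^3+\eps^2\tau_*M^2\bigr).
\]
Equation~\eqref{eq:four} follows for $\tau-\tau_0\ge1$. For shorter times
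it follows from $|Y'|\lesssim\eps$. \done

{\it (iii.b) Spreading along the channel.}--- Lemma 3 shows that the
motion is at most diffusive. It remains to show that the kicks received in
$\mathcal B$ do not cancel.

{\bf Lemma 4.} {\it Let $F=g$ and $T=C_0\Lambda\eps^{-2}$ with a large
constant $C_0$. For small $s$, the probability that $|Y_T|\ge3$ is at
least $2\Lambda^{-3}$.}

{\it Proof.} Passages through $\mathcal B$ last less than one time unit,
and different passages are more than two units apart. In
$\E Y_T^2=2\eps^2\iint_{\tau'<\tau}\E[A_{\tau'}A_\tau]$ we distinguish
three ranges.

The range $\tau-\tau'\ge\tau_*$ contributes
$O(T\delta\eps^2\Lambda^2\tau_*\Lambda^{1/2})=o(1)$, by
Eqs.~\eqref{eq:rpa} and \eqref{eq:four}.

For $1\le\tau-\tau'\le\tau_*$ the passages are different, so
$\lambda(\tau')/\lambda(\tau)\le1/e$. By Lemma 2,
$|D(\varphi_\tau\pm\varphi_{\tau'})|\ge(1-2/e)\sigma_0\Lambda$. The next
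two derivatives of these phases are $O(\Lambda)$, and the first two
derivatives of the amplitudes are $O(1)$. Two integrations by parts give
$\E[A_{\tau'}A_\tau]=O(\Lambda^{-2})$. This range contributes
$O(\eps^2T\tau_*\Lambda^{-2})=o(1)$.

The range $\tau-\tau'<1$ contributes $\eps^2\E\sum\mathcal K^2$, where
$\mathcal K$ is the integral of $A$ over one passage. We bound it from
below by keeping only passages near the point
$o=(0,r_1/2,0)\in\mathcal B$. Every horocycle is dense~\cite{Hed}. By
compactness, every horocycle arc of some fixed length contains a subarc of
fixed length in a prescribed small neighborhood of $o$. For small $\eta$
the same holds for our curves. Since $\psi$ is bounded, these subarcs
carry a probability bounded below at each integer time.

On an orbit through such a subarc, $\varphi'$ has exactly two zeros during
the passage, and both are simple. Let $\varphi_\pm$ be the phases there.
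The method of stationary phase gives
\[
\mathcal K=\Lambda^{-1/2}\Real\bigl(c_+e^{iN\varphi_+}
+c_-e^{iN\varphi_-}\bigr)+o(\Lambda^{-1/2}),
\]
where $c_\pm$ are bounded away from zero and bounded in $C^1$ along the
subarc. The derivatives $D\varphi_\pm$ are of size $\Lambda$ and have the
same sign. Moreover, $(\varphi_+-\varphi_-)/\Lambda$ is $C^1$-close to
$-\frac43(r_1^2-y_1^2-y_2^2)^{3/2}$, whose $y_1$-derivative is nonzero at
$o$. Thus all oscillating terms of $\mathcal K^2$ average out, and its
mean on the subarc is $\gtrsim\Lambda^{-1}$.

Summing over integer times gives
$\E Y_T^2\ge c\,\eps^2T/\Lambda-o(1)\ge10$ for large $C_0$. By the
Cauchy--Schwarz inequality, the probability of $|Y_T|\ge3$ is at least
$1/\E Y_T^4$. Equation~\eqref{eq:four} gives
$\E Y_T^4\lesssim\tau_*^4\Lambda^2$. \done

{\it (iv) Trapping and release.}--- We now prove the Proposition. Call
\emph{ring} the set where $|X|\le1/4$ and $\hat u$ lies on a closed level
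curve with $|Q|\le1/3$. We start at $t=0$ in its subset
\[
|X|\le\tfrac18,\qquad|Q|\le\tfrac1{10},\qquad|E|\le\tfrac14,\qquad
|I-I_s|\le b^{20},
\]
which has volume $\gtrsim s^4b^{20m+3}$. Averaging the measures of (iii)
over the base point of the horocycle gives the Liouville measure on
$\Sigma$. Hence the probability bounds of (iii) are bounds on volume
fractions of this set.

Since $R$ is flat, $I$ and $Z$ change by less than any power of $s$ during
times polynomial in $1/s$. As long as $X$ and $\hat u$ are bounded,
$Z-e(I)=\nu s^2(h+O(\delta))$, and so $|E|\le1/2$. The true and the
extended orbit therefore agree until $X$ or $\hat u$ leaves the large box.

We first show that most orbits stay in the ring until
$T_1=\Lambda^{-4}\eps^{-2}$. Let $\mathcal A$ be the action variable of
$Q$. On the ring its angle has a frequency of order $\Omega$. At fixed
$(I,J)$, the Hamiltonian $Z_0/(\nu b^2)$ depends on this angle only
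through terms $\delta F$. Its Poisson bracket is
$\{\,,\}_{\hat u}+(b/s)^2\{\,,\}_{\hat z}$, and the $\hat z$ motion has
speed $O(1)$. Each step of single-frequency averaging~\cite{ArnKozNei}
therefore reduces the angle-dependent part by a factor $O(1/\Omega)$.
Finitely many steps give a function
$\tilde{\mathcal A}=\mathcal A+O(\delta)$, independent of $\varphi$ and
with bounded derivatives, which changes at a rate $O(\eps^2)$ under $Z_0$.
Along the full system,
\[
\tilde{\mathcal A}'=\eps\Real(Fe^{iN\varphi})+O(\eps^2)
\]
until the orbit leaves the ring. Extend this $F$ by a cutoff. Leaving the
ring requires a change of order one in $X$ or $\tilde{\mathcal A}$. By
Eq.~\eqref{eq:path}, doing so before $T_1$ requires a change of order one
in the corresponding $Y$. Kolmogorov's chaining inequality and
Eq.~\eqref{eq:four} give
$\E\sup_{\tau\le T_1}Y_\tau^4\lesssim\tau_*^4\Lambda^{-8}$. Together with
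Lemma 4 and Eq.~\eqref{eq:path}, a fraction of at least $\Lambda^{-3}$ of
the extended orbits stays in the ring until $T_1$ and reaches $|X|=2$
before $T$.

Next we show that these orbits pass the gate. The set $\hat x\le3$,
$Q\le2$, $|X|\le2$ is compact. In its part where $Q\ge1$ or $|X|\ge3/2$,
the level curves of $Q$ are regular and lead to $\hat x=+\infty$. From
there an orbit reaches $\hat x=3$ within a time $O(1/\eta)$, during which
$Q$ and $X$ change by $O(\delta)$. So the orbit reaches $\hat x=3$ before
it can reach $Q=2$ or $|X|=2$, and up to then it is a true orbit. At that
moment $\hat y\ge-O(\delta)$. After a further bounded time it lies in the
quadrant $x>2b$, $y>b$.

We follow the rest of the orbit in the unscaled variables, with $L=x+y$.
In the quadrant, $W$ contributes nonnegative terms to $\dot x$ and
$\dot y$ for every $X$, since $S>0$ and $\mu\le1$. Assume for the moment
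\begin{equation}
\label{eq:boot}
|z|,|w|\le C_1\max(s,L),\qquad|I-I_s|\le2b^{20}+\sqrt{c_0}\,L^{20},
\end{equation}
with $C_1$ determined by the shell. The Hamiltonian $H_0$ has degree less
than $k$ in $\zeta$. So property (a) and Eq.~\eqref{eq:Z0} give
\[
\dot x\ge y^{19}-C(b^{20}+\sqrt{c_0}L^{20}),\qquad
\dot y\ge x^{19}-C(b^{20}+\sqrt{c_0}L^{20}),
\]
where $C$ does not depend on the chart. For small $c_0$ and $s$, the orbit
cannot leave the quadrant, and $\dot L\ge cL^{19}$. It reaches $L=\ell$
within a time $O(b^{-18})$.

It remains to verify Eq.~\eqref{eq:boot}. While $L\le s$, we have
$\dot X=O(s^N/b)$, and $h+\Lambda bs^{-2}Xa$ changes at a rate
$O(b^{20}/s+s^N/b)$. Both change by $o(1)$ in total, so $\hat z$ stays in
the shell and $|w|\le2s$. The change of $I$ is flat in $s$. While
$L\ge s$, the rates of change of $z$ and $|w|$ are
$O(\sqrt{c_0}L^{20})$, and that of $I$ is $O(c_0L^{k-1})$, again with
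constants independent of the chart. Dividing by $\dot L$ and integrating
gives changes $O(\sqrt{c_0}L^2)$ and $O(c_0L^{k-19})$. For small $c_0$
this improves Eq.~\eqref{eq:boot}, which thus holds up to $L=\ell$.

For small $\ell$, the passage from $L=3\ell/4$ to $L=\ell$ takes more than
one period, so an iterate of the map lies in $U$. In summary, a volume
$\gtrsim\Lambda^{-3}s^4b^{20m+3}$ first enters $U$ between the times
$t_1=T_1/\nu$ and $O(T/\nu+b^{-18})=O(\Lambda^5t_1)$. By
Eq.~\eqref{eq:kac} and the monotonicity of $P$,
\[
P(t_1)\gtrsim\frac{s^K}{t_1},\qquad K=B(20m+3)+84 .
\]
Here $t_1$ is a constant times $s^{-(2N-17B-40)}$, and $2N-17B-40>N$. As
$s$ varies continuously, $t_1$ takes every large value. This proves the
Proposition. \done

{\it (v) Occurrence near regular tori.}--- To prove the Corollary, let a
Diophantine Lagrangian torus of $f$ meet an open set $O$. We first create
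an open set of periodic points in $O$, as was done for area-preserving
maps in Ref.~\cite{GelTur}. Near the torus, $f$ equals its Birkhoff normal
form up to a flat remainder. An arbitrarily small perturbation removes
this remainder, makes the frequency rational, and makes the twist
nondegenerate. Near a point of the torus in $O$, the return map is then
the time-one map of a function of the actions with a nondegenerate
critical point. The Morse lemma, lifted to a symplectic change of
coordinates, turns this function into $\frac12\sum\pm p_i^2$. We add
$\frac12(2\pi/j)^2\sum\pm q_i^2$, with the same signs and a fixed cutoff.
For large $j$ this is a small perturbation, after which all nearby points
are periodic.

Thus there is a ball in $O$ whose iterates are disjoint until it returns,
and whose return map is the identity. Choose a smaller ball $U$ inside it.
Compose the map with the time-one map of a small positive multiple of
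$H_0$, cut off inside the larger ball and with Diophantine frequencies.
The multiple changes the constants above, including $c_0$, but not $\ell$.
The proof of the Theorem applies to the return map, and entry times are
multiplied by the period.

Hence $f$ lies in the closure of a union $\mathcal V_O$ of open sets, in
each of which $\gamma=1$ generically for some ball $U\subset O$. Countably
many of these sets cover $\mathcal V_O$, and its boundary is nowhere
dense. Letting $O$ run through a countable base proves the Corollary.
\done

{\it Outlook.}--- For the maps of the Theorem, diffusion along resonance
channels accounts for $P(t)$ up to a factor $t^\kappa$, and by
Eq.~\eqref{eq:kac} no other process can give a smaller exponent. The proof
uses neither a hierarchy of islands nor a drift. The power law results
from a continuum of channels which accumulate on a resonant torus. Since
the bounds hold on open sets, they exclude any asymptotic exponent
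$\gamma>1$ which is universal in high dimensions, in particular one that
grows with the dimension.

Three limitations remain. The number $n_0$ counts polynomials of degree in
the thousands, so the exponent of the four-dimensional map of
Ref.~\cite{LanBaeKet} is not determined here. The time at which the lower
bound sets in is not estimated, so larger exponents on accessible time
scales are not excluded. Finally, the Corollary concerns suitable initial
regions. Whether a generic higher-dimensional map with a mixed phase space
has $\gamma=1$ for an arbitrary region in the chaotic sea depends on the
global connectivity of the Arnold web.

\end{document}
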